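\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bN}{\mathbf N}
\newcommand{\sK}{\mathsf K}
\newcommand{\cf}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Operator product expansions and reflection relations in the sinh-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
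We prove an operator product expansion (OPE) to all orders for the sinh-Gordon model, for every $\gamma\in(0,2)$ and every coupling $\mu>0$. We construct all renormalized Wick monomials in the field and its derivatives, and show that any product of local fields can be expanded in them. The expansion converges geometrically whenever a circle separates the product from the other observables. We also prove the reflection relations conjectured by Fateev, Lukyanov, Zamolodchikov and Zamolodchikov, as identities between local fields in a strip around the real axis. Finally, we express the fusion of two large vertex fields through the DOZZ formula, and deduce that no expansion with finitely many fields at each order exists. The main tools are Carleman estimates and a virial inequality in radial quantization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We begin by recalling the problem and what is known about it. We then define the model and its local fields, and state our three theorems.

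\subsection{The operator product expansion}
Wilson \cite{Wilson} proposed that in a quantum field theory, a product of local fields at nearby points has an expansion
\[
F_1(x)F_2(0)\sim\sum_i C_i(x)\Phi_i(0).
\]
It should hold in every correlation function, with coefficients that do not depend on the other observables. In a conformal theory one expects convergence \cite{PRER}. For Liouville theory the leading terms were found in \cite{BW}, and the full expansion in \cite{GKRV}.

Less is known without conformal symmetry. The OPE converges at each order of $\varphi^4_4$ perturbation theory \cite{HK}, and an asymptotic OPE follows from a phase space hypothesis \cite{Bos}. For the sine-Gordon model with $\beta<4\pi$, Karrila, Virtanen and Webb \cite{KVW} identified the singular terms in the product of two derivative fields. Gubinelli and Paulovics \cite{GP} have since constructed several families of composite fields in the massive sine-Gordon model below $6\pi$. The authors of \cite{KVW} ask for expansions to all orders that include vertex fields and cover the whole subcritical range. In \cite[Remark 1.2(7)]{KVW} they also pose the problem for the sinh-Gordon model, which is our subject.

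The method of \cite{KVW} is a convergent expansion in the coupling. It has no sinh-Gordon counterpart, since the interaction has only finitely many moments. Even the form of the answer is unclear, because the model can be viewed as a perturbation either of the free field or of Liouville theory (see \cite{KLM}). The second view led Fateev, Lukyanov, Zamolodchikov and Zamolodchikov \cite{FLZZ} to conjecture two \emph{reflection relations}, on which they based their derivation of the exact one-point function. We show that both views have a precise meaning. Earlier probabilistic work on the model, such as \cite{ABBD,BOW,GGV}, concerns its large-distance behaviour. We know of no earlier proof of an OPE or of a reflection relation for it.

\subsection{The sinh-Gordon model and its local fields}
Fix $\gamma\in(0,2)$ and $\mu>0$, and let $Q=\frac2\gamma+\frac\gamma2$. Write $\D_r$ for the disc of radius $r$ about the origin and $\D=\D_1$. Let $\Omega\supset\overline\D$ be a bounded smooth domain. Let $\varphi$ be the Dirichlet Gaussian free field (GFF) on $\Omega$, with covariance singularity $\log|x-y|^{-1}$ and circle averages $\varphi_\epsilon$. Let
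\[
M_\pm(d^2x)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\pm\gamma\varphi_\epsilon(x)}d^2x
\]
be its multiplicative chaos measures \cite{RV}. Take $0\le\psi\in C_c(\Omega)$ with $\psi=1$ on $\D$. The model is
\[
\cf{\,\cdot\,}=Z^{-1}\E\big[\,\cdot\;e^{-I(\Omega)}\big],\qquad I(B)=\mu\int_B\psi\,d(M_++M_-),\qquad Z=\E e^{-I(\Omega)}.
\]
The unit radius is only a normalization, since rescaling space changes $\mu$.

Let $X_t=(B_t,Y_t)$ be the restriction of $\varphi$ to the circle of radius $e^{-t}$, split into its mean $B_t$ and the remainder $Y_t$. Let $\nu$ be the law of the mean zero GFF on the circle, and put $\cH=L^2(dc\otimes\nu(dY))$, where $c\in\R$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $\cH$, the latter antilinear in its first entry. For $0\le s\le t$ let $I(s,t)=I(\D_{e^{-s}}\setminus\D_{e^{-t}})$ and
\[
U(s,t)g(c,Y)=\E\big[e^{-I(s,t)}g(X_t)\,\big|\,X_s=(c,Y)\big].
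\]
These operators are contractions of $\cH$ and satisfy $U(s,t)U(t,t')=U(s,t')$. They do not depend on $\Omega$ or $\psi$. We use the following three notions.

\begin{itemize}
\item An \emph{insertion of radius} $r=e^{-T}$ is a vector $A\in\cH$, viewed as a function of $X_T$. An observable $a$ of the field in $\D_r$ corresponds to $A=\E[ae^{-I(\D_r)}|X_T]$.
\item A \emph{spectator at distance} $R=e^{-t}$ is a bounded linear functional $\cO$ on $\cH$. For $r\le R$ we put $\cf{A\,\cO}=\cO(U(t,T)A)$.
\item A \emph{local field of order} $\Delta$ is a family $(F(t))_{t\ge0}$ in $\cH$ with $F(s)=U(s,t)F(t)$ and $\|F(t)\|\le Ce^{\Delta t}$. We put $\cf{F\,\cO}=\cO(F(t))$.
\end{itemize}

Thus a local field is an insertion that fits in arbitrarily small discs at polynomial cost, much as in \cite{Bos}. Section \ref{sec:examples} shows that these notions cover the usual objects. The derivative fields $\partial\varphi,\bar\partial\varphi$ and the vertex fields $V_\alpha=\lim\epsilon^{\alpha^2/2}e^{\alpha\varphi_\epsilon}$, $\alpha\in(-Q,Q)$, are local fields. Products of local fields at distinct points are insertions. Square integrable observables supported away from the origin are spectators, and so are products of local fields at other points of $\D$.

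Let $P$ be a monomial in the variables $\partial^n\varphi,\bar\partial^n\varphi$, $n\ge1$, and let $|P|$ be its total number of derivatives. We allow $P=1$. Let $h_P(Y)$ be the value of $P$ at the origin on the harmonic extension of $Y$ to $\D$, Wick ordered with respect to $\nu$. Define
\[
f_P^\alpha(t)=e^{\alpha c-\alpha^2t/2+|P|t}\,h_P(Y)=\sum_{j\ge0}\alpha^jf_{P,j}(t).
\]
In the free theory, $f_{P,j}(t)$ represents the Wick monomial $:\!P\varphi^j\!:(0)/j!$ on the circle of radius $e^{-t}$.

\subsection{The main results}

\begin{theorem}\label{th:ope}
There are linearly independent local fields $\Phi_{P,j}$, depending only on $\gamma$ and $\mu$, such that the following claims hold.
\begin{enumerate}
\item They are renormalized Wick monomials: for $t\ge0$,
\[
\big\|e^{-c^2/(4+4t)}\big(\Phi_{P,j}(t)-f_{P,j}(t)\big)\big\|\le C_P100^je^{(|P|-1/10)t}.
\]
\item Let $N\ge0$ be an integer, $\eta\in(0,1)$ and $E=N+1-\eta$. There is $K<\infty$, and for each $r\in(0,1)$ there are linear functionals $C_{P,j}$ on $\cH$ of norm at most $(e/r)^K$, such that
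\begin{equation}\label{eq:ope}
\bigg|\cf{A\,\cO}-\sum_{|P|\le N}\ \sum_{j\le K\log(e/r)}C_{P,j}(A)\cf{\Phi_{P,j}\,\cO}\bigg|\le\bigg(\frac{2E/\eta}{(R/r)^{2E}-1}\bigg)^{1/2}\|A\|\,\|\cO\|.
\end{equation}
This holds for every insertion $A$ of radius $r$, every $R\in(r,1]$ and every spectator $\cO$ at distance $R$.
\item Fix $R=e^{-t}\le1$. The vectors $\Phi_{P,j}(t)$ span a dense subspace of $\cH$. Order them by $|P|+j$, and let $\Theta_1,\Theta_2,\dots$ be the local fields obtained by Gram--Schmidt orthonormalization at time $t$. For $A$ of radius $r<R$ and $\cO$ at distance $R$,
\[
\cf{A\,\cO}=\sum_{m\ge1}\big(\Theta_m(t),U(t,T)A\big)\cf{\Theta_m\,\cO}.
\]
The series converges absolutely. Any partial sum whose span contains the monomials in \eqref{eq:ope} satisfies the error bound of \eqref{eq:ope}.
\item For every insertion $A$ of radius $r<1$ there are local fields $F_0,F_1,\dots$ with $\|F_n(t)\|\le C_ne^{(n+2)t}\|A\|$ such that, for all $M\ge1$ and all spectators at distance $R\in(r,1]$,
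\[
\Big|\cf{A\,\cO}-\sum_{n<M}r^n\cf{F_n\,\cO}\Big|\le C_M(r/R)^M\|A\|\,\|\cO\|.
\]
The constants do not depend on $r$ or $A$.
\end{enumerate}
\end{theorem}

Take $A=F_1(x)F_2(0)$ with $F_1,F_2$ of orders $\Delta_1,\Delta_2$, and $r=2|x|$. By Lemma \ref{le:prod}, the error in \eqref{eq:ope} is then $O(|x|^{N-\Delta_1-\Delta_2})$. So \eqref{eq:ope} is an asymptotic expansion to all orders as $x\to0$. For fixed $r<R$, its error tends to zero geometrically as $N\to\infty$.

The Liouville reflection coefficient is
\[
\cR(\alpha)=-\bigg(\pi\mu\frac{\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\bigg)^{\frac2\gamma(Q-\alpha)}
\frac{\Gamma(-\frac\gamma2(Q-\alpha))\,\Gamma(-\frac2\gamma(Q-\alpha))}{\Gamma(\frac\gamma2(Q-\alpha))\,\Gamma(\frac2\gamma(Q-\alpha))}.
\]

\begin{theorem}\label{th:refl}
For each $t\ge0$, the map $\alpha\mapsto V_\alpha(t)\in\cH$ extends from $(-Q,Q)$ to a meromorphic function on $\{|\Im\alpha|<2\}$, with no poles in $\{|\Re\alpha|\le2Q\}$. Away from the poles $V_\alpha$ is a local field, and
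\begin{equation}\label{eq:refl}
V_\alpha=\cR(\alpha)V_{2Q-\alpha},\qquad V_{-\alpha}=\cR(\alpha)V_{\alpha-2Q}.
\end{equation}
\end{theorem}

Let $C^{\rm DOZZ}$ be the Liouville structure constant \cite{KRV}, normalized as in \cite{GKRV}.

\begin{theorem}\label{th:fusion}
Let $\alpha_1,\alpha_2<Q$ with $\alpha_1+\alpha_2>Q$, and put $D=\frac{Q^2}2-\sum_{i}\alpha_i(Q-\frac{\alpha_i}2)$.
\begin{enumerate}
\item For every spectator $\cO$, as $x\to0$,
\[
\cf{V_{\alpha_1}(x)V_{\alpha_2}(0)\cO}=\frac1{4\pi}\int_0^{\sqrt2}C^{\rm DOZZ}(\alpha_1,\alpha_2,Q-ip)\,|x|^{D+p^2/2}\cf{V_{Q+ip}\,\cO}\,dp+O(|x|^{D+1}).
\]
In particular, the left side equals
\[
\frac{|x|^D}{(\log|x|^{-1})^{3/2}}\bigg(\frac{\partial_3C^{\rm DOZZ}(\alpha_1,\alpha_2,Q)}{4\sqrt{2\pi}}\,\partial_\alpha\cf{V_\alpha\,\cO}\big|_{\alpha=Q}+o(1)\bigg).
\]
\item Let $\epsilon>0$. There is no finite collection of local fields $F_i$ and functions $c_i$ such that
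\[
\cf{V_{\alpha_1}(x)V_{\alpha_2}(0)\cO}=\sum_ic_i(x)\cf{F_i\,\cO}+O(|x|^{D+\epsilon})
\]
for every bounded observable $\cO$ supported away from the origin.
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the scope of these results are in order.
\begin{enumerate}
\item The number of fields in \eqref{eq:ope} grows like $\log(1/r)$. By Theorem \ref{th:fusion}(2), no fixed finite family suffices. Informally, the interaction confines $B_T$ to $[-QT,QT]$, so the number of states of bounded energy is of order $T$. We do not claim that the logarithmic count is optimal.
\item The fields $\Phi_{P,j}$ and the coefficients are obtained by duality and are not given in closed form. Like any renormalized fields, they are not unique. The coefficients in \eqref{eq:ope} depend on $N$ but not on $R$. Those in item (3) depend on $R$ but not on $N$.
\item The relations \eqref{eq:refl} were formulated in \cite{FLZZ} for one-point functions in the plane. Here they hold against all spectators. We do not obtain the continuation to $|\Im\alpha|\ge2$.
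\item As in \cite{KVW}, we work in finite volume. The fields and coefficients do not depend on $\Omega$ or $\psi$, which enter only through the functional $\cO$.
\end{enumerate}
\end{remark}

Section \ref{sec:radial} contains the probabilistic estimates. Section \ref{sec:energy} proves a weighted energy inequality, which rests on the fact that the interaction weakens towards the origin. In Section \ref{sec:fields} we use it as a Carleman estimate to construct the $\Phi_{P,j}$. In Section \ref{sec:ope} we use it as a virial inequality to prove the OPE. Section \ref{sec:refl} proves Theorems \ref{th:refl} and \ref{th:fusion} by comparison with Liouville theory.

The energy inequality is a form of the logarithmic convexity method of \cite{AN,EKPV}. Existence by duality follows H\"ormander \cite{Hor}. The virial argument is modelled on the proof by Froese and Herbst \cite{FH} that decay rates of eigenfunctions are determined by thresholds.

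\section{Radial quantization and basic estimates}\label{sec:radial}

Here we describe the process $X_t$, bound the operators $U(s,t)$, and check the examples given in the introduction.

\subsection{The radial process}
The facts in this paragraph are standard; see \cite{GKRV,RV}. Write
\[
Y(\theta)=\sum_{n\ge1}n^{-1/2}(x_n\cos n\theta-y_n\sin n\theta).
\]
Under $\nu$ the $x_n,y_n$ are independent standard Gaussians. The process $X_t$ is Markov. Given its initial value, $B$ is a standard Brownian motion, and the $x_n,y_n$ are independent Ornstein--Uhlenbeck processes of rate $n$. Its semigroup is $e^{-tH_0}$ with $H_0=-\frac12\partial_c^2+\bN$. The $h_P$ form an orthogonal basis of $L^2(\nu)$, and $\bN h_P=|P|h_P$. Moreover $I(s,t)=I^+(s,t)+I^-(s,t)$, where
\[
I^\pm(s,t)=\mu\int_s^t\int_0^{2\pi}e^{\pm\gamma B_u-\gamma Qu}\,\mathsf M_\pm(du\,d\theta)
\]
and $\mathsf M_\pm$ is the chaos measure of $\pm\gamma Y$. When $Y$ is stationary, $\E\mathsf M_\pm$ is Lebesgue measure, and the $\mathsf M_\pm$-mass of a strip has all negative moments.

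Let $\E^b$ denote expectation when $B$ has drift $b$. If $B_t=c$ and $Y_t$ has law $\nu$, the identity $\gamma Q=2+\gamma^2/2$ gives
\begin{equation}\label{eq:mean}
\E^bI^\pm(n,n+1)\le C_b\,e^{\gamma(\pm c-Qt)}e^{-(2\mp\gamma b)(n-t)},\qquad n\ge t.
\end{equation}
We combine this with the bound $\|1-e^{-I}\|_{L^{1/\lambda}}\le(\E I)^\lambda$, valid for $I\ge0$ and $\lambda\in(0,1]$. Note also that $|U(s,t)g|\le e^{-(t-s)H_0}|g|$, so $U(s,t)$ acts on functions of exponential growth in $c$. Put
\[
\omega_t(c)=e^{(|c|-Qt)_+},\qquad m_s(Y)=\exp\Big(\frac12\sum_{n\ge1}\frac{x_n^2+y_n^2}{e^{2ns}+1}\Big).
\]
Then $m_s\in L^q(\nu)$ for $q<e^{2s}+1$.

\begin{lemma}\label{le:basic}
The following bounds hold with constants independent of $t\ge0$.
\begin{enumerate}
\item For $s>0$ and $b\in\R$, we have $|e^{-sH_0}g|\le Ce^{bc}m_s(Y)\|e^{-bc}g\|$.
\item For $s>0$ and $b\ge0$, we have $\|\omega_t^bU(t,t+s)\omega_t^b\|\le C$.
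\item For $p>1$, $b\ge0$, and $s$ large enough depending on $p$,
\[
\|U(t,t+s)g\|\le C(1+t)^{1/2}\sup_c\omega_t(c)^{-b}\|g(c,\cdot)\|_{L^p(\nu)}.
\]
If $p=2$, any $s>0$ is allowed.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Cauchy--Schwarz to the kernel of $e^{-sH_0}$. By Mehler's formula, the $L^2(\nu)$-norm of the kernel of $e^{-s\bN}$ started at $Y$ is a constant times $m_s(Y)$.

(2) Let $B_t=c$ and let $Y$ be stationary. Put $\xi=\sup_{t\le u\le t+s}|B_u-c|$, and let $\mathsf M$ be the smaller of the two chaos masses of $[t,t+s]\times[0,2\pi]$. Then $I(t,t+s)\ge\mu e^{\gamma(|c|-Qt-Qs-\xi)}\mathsf M$, and so
\[
\omega_t^b(B_t)\,\omega_t^b(B_{t+s})\,e^{-I(t,t+s)}\le\Xi:=Ce^{3b\xi}(1+\mathsf M^{-2b/\gamma}).
\]
The variable $\Xi$ has all moments and does not depend on $c$. Write $\tilde g(Y)=\|g(\cdot,Y)\|_{L^2(dc)}$. Cauchy--Schwarz in $c$ gives
\[
|(f,\omega_t^bU(t,t+s)\omega_t^bg)|\le\E[\Xi\tilde f(Y_t)\tilde g(Y_{t+s})].
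\]
By hypercontractivity \cite{Nelson}, $\tilde f(Y_t)\tilde g(Y_{t+s})$ has norm at most $\|f\|\|g\|$ in $L^{2/(1+e^{-s})}$. H\"older's inequality gives the claim.

(3) By hypercontractivity, the $L^2(\nu)$-norm of $U(t+\frac s2,t+s)g$ at $c$ is at most $C\omega_t(c)^b$ times the supremum in the claim. Since $\int\omega_t^{-2}dc=2Qt+1$, it remains to apply (2) to $U(t,t+\frac s2)$ with exponent $b+1$.
\end{proof}

\subsection{Examples of local fields, insertions and spectators}\label{sec:examples}
For $\alpha\in(-Q,Q)$, Girsanov's theorem gives the usual representation of the vertex field:
\begin{equation}\label{eq:vertex}
V_\alpha(t)=\lim_{n\to\infty}U(t,n)f_1^\alpha(n)=e^{\alpha c-\alpha^2t/2}\,\E^\alpha\big[e^{-I(t,\infty)}\,\big|\,X_t=(c,Y)\big].
\end{equation}
By Lemma \ref{le:basic}(3), this is a local field of any order larger than $Q|\alpha|-\alpha^2/2$.

The average of $\partial\varphi$ over $\D_{e^{-n}}$ is $f_{\partial\varphi,0}(n)$ evaluated at $X_n$. By \eqref{eq:mean} and H\"older's inequality, consecutive terms of the sequence $U(t,n)f_{\partial\varphi,0}(n)$ differ in $L^{8/7}(\nu)$ by at most $C\omega_t^\gamma e^{n}e^{-3(n-t)/2}$. The same bound controls the effect of the interaction inside $\D_{e^{-n}}$. By Lemma \ref{le:basic}(3), the limit $\partial\varphi$ is a local field of any order larger than $1$. The same holds for $\bar\partial\varphi$.

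To place a local field $F$ at a point $x\in\D$, choose a small disc of radius $e^{-t}$ about $x$. Remove the interaction inside it, and multiply by $F(t)$ evaluated on the field on its boundary. By the Markov property, the resulting expectations do not depend on $t$.

\begin{lemma}\label{le:prod}
\begin{enumerate}
\item Local fields $F_1,\dots,F_n$ of orders $\Delta_i$ at distinct points $x_i\in\D_r$ define an insertion $A$ of radius $r$. If $|x_i|\le r/2$ and $|x_i-x_j|\ge\delta r$ for $i\ne j$, then
$\|A\|\le C_\delta\,r^{-\sum\Delta_i}\log^{1/2}(e/r)$.
\item Let $R=e^{-t}<R'\le1$, and let $\cO$ be a square integrable function of the GFF outside $\D_{R'}$. Then $g\mapsto Z^{-1}\E[g(X_t)\,\cO\,e^{-I(\Omega\setminus\D_R)}]$ is bounded on $\cH$. This remains true if local fields are placed at distinct points of $\D\setminus\overline{\D}_{R'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{le:basic}(1), $|F_i(t)|\le Cm_s(Y)\|F_i(t+s)\|$, and we may take $s$ so large that $m_s\in L^{2n}(\nu)$.

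For (1), first condition on $X_{T'}=(c,Y)$, where $T'>T$ and the corresponding circle surrounds all the small discs. If $Y$ has law $\nu$, the field inside is a whole-plane GFF up to a constant. Its mean zero part on each small circle then has law $\nu$. By H\"older's inequality, the conditional expectation has $L^2(\nu)$-norm at most $C\prod_i\|F_i(t+s)\|$ for every $c$. Now apply Lemma \ref{le:basic}(3) to $U(T,T')$. Under the stated separation, $T'-T$ and $t-T$ can be chosen independently of $r$.

For (2), note that on any circle bounding a disc in $\D$, the whole-plane GFF is the sum of $\varphi$ and an independent centred field. As $m_s^q$ is convex for $q\ge1$, Jensen's inequality gives $\E m_s(Y)^q\le\int m_s^qd\nu$ for the mean zero part $Y$ of $\varphi$ on that circle. Condition on the field outside $\D_{R'}$, and apply Lemma \ref{le:basic}(1) with $s=\log(R'/R)$. This $m_s$ lies in $L^q(\nu)$ for some $q>2$, and any additional local fields have all moments. H\"older's inequality completes the proof.
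\end{proof}

\section{A weighted energy inequality}\label{sec:energy}

For $\gamma\ge\sqrt2$ the interaction on a single circle is not a function. We therefore compute with bounded approximations and pass to the limit in the results.

\subsection{Bounded approximations}
Let $Y^k$ be the sum of the first $k$ modes of $Y$, and let $v_k$ be its variance under $\nu$. Define
\[
\mathcal V_k=\mu\sum_\pm e^{\pm\gamma c-\gamma Qt}\int_0^{2\pi}e^{\pm\gamma Y^k(\theta)-\gamma^2v_k/2}d\theta,\qquad W_k=\frac{\mathcal V_k}{1+\mathcal V_k/L_k},\qquad H_k(t)=H_0+W_k(t).
\]
The function $W_k\ge0$ and its derivatives in $(t,c)$ are bounded, and
\begin{equation}\label{eq:mono}
(\partial_t+v\partial_c)W_k\le0\qquad\text{whenever }|v|\le Q.
\end{equation}
For stationary $Y$, the integral $\int_s^t\mathcal V_k(u,X_u)du$ is the conditional expectation of $I(s,t)$ given $B$ and the first $k$ modes. It therefore converges to $I(s,t)$ in $L^1$ for each initial value $c$. As $\mathcal V_k-W_k\le\mathcal V_k^2/L_k$, we can choose $L_k$ so large that the same is true of $\int_s^tW_k(u,X_u)du$. Let $U_k(s,t)$ be the corresponding Feynman--Kac operators. By Jensen's inequality and dominated convergence, $U_k\to U$ and $U_k^*\to U^*$ strongly. All these operators are dominated by $e^{-(t-s)H_0}$. So on vectors for which all the norms $\|e^{b|c|}\cdot\|$ are finite, the convergence holds in each of these norms.

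Let $\cD$ be the set of $w$ with $e^{bc}w\in\operatorname{Dom}H_0$ for all $b\in\R$. Call a path $w(t)$ \emph{regular} if each $e^{bc}w(t)$ is $C^1$ in $\cH$ and continuous in $\operatorname{Dom}H_0$. The operator $e^{bc}H_0e^{-bc}$ generates a strongly continuous semigroup and has domain $\operatorname{Dom}H_0$. The theory of bounded $C^1$ perturbations \cite{Phillips} thus shows that, for $w\in\cD$, the path $t\mapsto U_k(s,t)^*w$ is regular and solves $(\partial_t+H_k)w=0$.

\subsection{The inequality}
Fix a smooth even function $\sigma$ with $\sigma(0)=0$ and
\[
0<\sigma''\le\tfrac12,\qquad\sigma''(a)=\tfrac12\ \text{ for }|a|\le1,\qquad\sigma''(a)=\tfrac1{2a^2}\ \text{ for }|a|\ge2.
\]
Then $|\sigma'(a)|\le\min(|a|/2,2)$. From now on
\[
\tau=1+t,\qquad a=c/\tau,\qquad S(t,c)=\tau\sigma(a).
\]
We have $0\le S\le\min(c^2/4\tau,2|c|)$, and $S=c^2/4\tau$ for $|a|\le1$. By convexity, $S\ge|c|/4$ for $|a|\ge1$ and $S\ge|c|/8$ for $|a|\ge\frac12$. Put $C_0=\frac14\|\sigma''''\|_\infty$ and
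\[
G_t(z)=\int\sigma''(a)\Big(|\partial_cz|^2+\frac{a^2}4|z|^2\Big)\,dc\,d\nu.
\]

\begin{lemma}\label{le:energy}
Let $\cS=\varepsilon S+\phi(t)$, with $\varepsilon\in\{0,1\}$ and $\phi$ smooth. For a regular path $w$, put
\[
z=e^\cS w,\qquad g=e^\cS(\partial_t+H_k)w,\qquad\sK=H_k-\cS_t-\tfrac12\cS_c^2.
\]
Then $\frac d{dt}\|z\|^2=-2(z,\sK z)+2\Re(z,g)$, and
\begin{equation}\label{eq:energy}
\frac d{dt}(z,\sK z)\le-2\|\sK z\|^2+2\Re(\sK z,g)-\frac\varepsilon\tau G_t(z)-\Big(\phi''-\frac{\varepsilon C_0}{\tau^3}\Big)\|z\|^2.
\end{equation}
If $\phi=0$, then $\sK\ge\bN$.
\end{lemma}

\begin{proof}
Let $v=\cS_c$ and $\mathsf A=v\partial_c+\frac12v_c$. This operator is antisymmetric and commutes with $\bN$. A direct computation gives $g=(\partial_t+\mathsf A+\sK)z$. This proves the first identity, and shows that
\[
\frac d{dt}(z,\sK z)=-2\|\sK z\|^2+2\Re(\sK z,g)-2\Re(\sK z,\mathsf Az)+(z,(\partial_t\sK)z).
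\]
After integration by parts in $c$, the last two terms add up to
\[
-\int\cS_{cc}|\partial_cz|^2+\int\Big(\tfrac14\cS_{cccc}+(\partial_t+v\partial_c)W_k-\big(\cS_{tt}+2v\cS_{tc}+v^2\cS_{cc}\big)\Big)|z|^2.
\]
The term with $W_k$ is nonpositive by \eqref{eq:mono}, since $|v|\le2<Q$. Furthermore,
\[
\cS_{cc}=\frac{\varepsilon\sigma''}\tau,\qquad\cS_{cccc}=\frac{\varepsilon\sigma''''}{\tau^3},\qquad\cS_{tt}+2v\cS_{tc}+v^2\cS_{cc}=\phi''+\frac\varepsilon\tau\sigma''(a-\sigma')^2.
\]
As $(a-\sigma')^2\ge a^2/4$, this gives \eqref{eq:energy}. Finally, $S_t+\frac12S_c^2=\sigma-a\sigma'+\frac12\sigma'^2$ vanishes at $a=0$ and has $a$-derivative $\sigma''\cdot(\sigma'-a)$. It is therefore nonpositive, which proves the last claim.
\end{proof}

We record the consequences for $g=0$ and $\phi=0$. For a nonzero solution, the \emph{frequency} is
\[
\Lambda=(z,\sK z)/\|z\|^2=-\tfrac d{dt}\log\|z\|\ge0.
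\]
By \eqref{eq:energy} and Cauchy--Schwarz,
\begin{equation}\label{eq:freq}
\frac d{dt}\Big(\Lambda+\frac{\varepsilon C_0}{2\tau^2}\Big)\le-\frac\varepsilon\tau G_t\big(z/\|z\|\big).
\end{equation}
For $\varepsilon=0$ the frequency is thus nonincreasing. For $\varepsilon=1$ the norm $\|z\|$ is nonincreasing. Letting $k\to\infty$, and using density and duality, we get
\begin{equation}\label{eq:convex}
t\mapsto\|U(s,t)^*w\|\ \text{ is log-convex for }w\in\cH,\qquad\big\|e^{-S(s)}U(s,t)e^{S(t)}\big\|\le1.
\end{equation}

\section{Renormalized Wick monomials -- Proof of Theorem \ref{th:ope}(1)}\label{sec:fields}

A local field solves the radial heat equation in its ill-posed direction, for all times. We construct such solutions by duality.

Call $u$ a \emph{$k$-solution} if $\int(u,(\partial_t+H_k)w)\,dt=0$ for every regular path $w$ with compact support in $(0,\infty)$.

\begin{lemma}\label{le:weak}
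Suppose that, along a subsequence, $k$-solutions $u_k$ converge weakly to $u$ in $L^2((0,t);e^{2|c|}\cH)$ for each $t$. Then there are $F(s)\in\cH$, $s\ge0$, such that $F(s)=U(s,t)u(t)$ for almost every $t>s$. They satisfy $F(s)=U(s,s')F(s')$ for $s\le s'$.
\end{lemma}

\begin{proof}
Test $u_k$ against $\chi(t)U_k(s,t)^*w_0$, with $\chi\in C_c^\infty(s,\infty)$ and $w_0\in\cD$. In the limit we get $\int\chi'(t)(U(s,t)u(t),w_0)\,dt=0$. By Lemma \ref{le:basic}(2), $U(s,t)u(t)$ is a locally integrable $\cH$-valued function of $t>s$. It is therefore almost everywhere equal to a constant $F(s)$. The last claim follows from $U(s,t)=U(s,s')U(s',t)$.
\end{proof}

Since $S\le c^2/4\tau$, the next proposition contains Theorem \ref{th:ope}(1).

\begin{proposition}\label{pr:fields}
There are linearly independent local fields $\Phi_{P,j}$ with
\begin{align}
\|e^{-S(t)}(\Phi_{P,j}(t)-f_{P,j}(t))\|&\le C_P100^je^{(|P|-1/10)t},\label{eq:asym}\\
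\|\Phi_{P,j}(t)\|&\le C_P100^je^{(|P|+1+2Q)t}.\label{eq:order}
\end{align}
\end{proposition}

\begin{proof}
\underline{Step 1: Free monomials are approximate solutions.}
We claim that for complex $|\alpha|\le\frac1{100}$ and $0\le s\le1$,
\begin{equation}\label{eq:approx}
\big\|e^{-S(t)}\big(U(t,t+s)f_P^\alpha(t+s)-f_P^\alpha(t)\big)\big\|\le C_Pe^{(|P|-1/5)t}.
\end{equation}
Indeed $f_P^\alpha(t)=e^{-sH_0}f_P^\alpha(t+s)$. By H\"older's inequality and \eqref{eq:mean}, the $L^2(\nu)$-norm of the difference at $c$ is at most
\[
C_P\,e^{|P|t+|c|/100+t/20000}\min\big(1,e^{\gamma(|c|-Qt)/4}\big).
\]
For $|c|\le\tau$ the last factor is at most $Ce^{-3t/8}$, because $\gamma(Q-1)\ge\frac32$. For $|c|\ge\tau$ we use $e^{-S}\le e^{-|c|/4}$. This proves \eqref{eq:approx}. The same proof applies to $U_k$, uniformly in $k$. By Cauchy's estimate, both bounds hold for $f:=f_{P,j}$ with an extra factor $100^j$.

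Fix a smooth probability density $\zeta$ supported in $(0,1)$, and put
\[
\tilde f_k(t)=\int\zeta(s)U_k(t,t+s)f(t+s)\,ds,\qquad e_k(t)=\int\zeta'(s)\big[U_k(t,t+s)f(t+s)-f(t)\big]ds.
\]
Both $e^{-S}(\tilde f_k-f)$ and $e^{-S}e_k$ have norm at most $C_P100^je^{(|P|-1/5)t}$. Let $w$ be a regular path with compact support in $(0,\infty)$. We have $\partial_t[U_k(t,u)^*w(t)]=U_k(t,u)^*(\partial_t+H_k)w$. Substituting $u=t+s$ and integrating by parts in $t$, we find
\[
\int(\tilde f_k,(\partial_t+H_k)w)\,dt=\int(e_k,w)\,dt.
\]

\underline{Step 2: Removing the error.}
Take $\cS=S+(|P|-\frac1{10})t+(C_0+1)/(2\tau)$ in Lemma \ref{le:energy}. The first two terms on the right of \eqref{eq:energy} add up to at most $\frac12\|g\|^2$. Integration in $t$ gives the Carleman estimate
\[
\int\tau^{-3}\|e^\cS w\|^2dt\le\frac12\int\|e^\cS(\partial_t+H_k)w\|^2dt.
\]
By Step 1, $\int\tau^3\|e^{-\cS}e_k\|^2dt\le C_P100^{2j}$. Hence $e^\cS(\partial_t+H_k)w\mapsto\int(e_k,w)dt$ is a well defined functional on a subspace of $L^2(\R_+;\cH)$, of norm at most $C_P100^j$. The Riesz theorem gives $v_k$ with
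\[
\int(v_k,(\partial_t+H_k)w)\,dt=\int(e_k,w)\,dt,\qquad\int\|e^{-\cS}v_k\|^2dt\le C_P100^{2j}.
\]
Thus $u_k=\tilde f_k-v_k$ is a $k$-solution, and $\int\|e^{-\cS}(u_k-f)\|^2dt\le C_P100^{2j}$.

\underline{Step 3: The limit.}
Let $u$ be a weak limit of a subsequence of $u_k$. It satisfies the same bound. Let $\Phi_{P,j}$ be the family given by Lemma \ref{le:weak}. Then
\[
\Phi_{P,j}(s)-f(s)=\int_s^{s+1}\Big(U(s,t)\big(u(t)-f(t)\big)+U(s,t)f(t)-f(s)\Big)dt,
\]
and \eqref{eq:asym} follows from \eqref{eq:convex} and \eqref{eq:approx}. By Cauchy's estimate, $\|e^{-S}f(t)\|\le C_P100^je^{(|P|+1)t}$. Since $e^{S(t+1)}\le e^{2Qt}\omega_t^2$, Lemma \ref{le:basic}(2) applied to $\Phi_{P,j}(t)=U(t,t+1)\Phi_{P,j}(t+1)$ gives \eqref{eq:order}.

Finally, consider a nontrivial finite combination of the $f_{P,j}(t)$, and choose $P$ occurring in it with $|P|$ maximal. After multiplication by $e^{-|P|t}$, its $h_P$-component is a polynomial in $c$ whose degree and leading coefficient do not depend on $t$. The $L^2[-1,1]$-norm of this polynomial is bounded below. By \eqref{eq:asym}, the same combination of the $\Phi_{P,j}(t)$ is nonzero for large $t$.
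\end{proof}

\section{The OPE -- Proof of Theorem \ref{th:ope}(2)--(4)}\label{sec:ope}

The expansion is dual to a decay statement. If a vector is almost orthogonal to the monomials with at most $N$ derivatives, then it decays at a rate close to $N+1$ or faster when propagated towards the origin. We prove this first.

\subsection{A lower bound for the virial term}

\begin{lemma}\label{le:gabor}
Given $N$ and $\eta\in(0,1)$, there are $\theta>0$ and $t_*$ with the following property. Let $t\ge t_*$, and let $z\in\cD$ satisfy $\|z\|=1$, $(z,\bN z)\le N+1-\eta$ and
\begin{equation}\label{eq:small}
|(e^{\alpha c-S(t)}h_P,z)|\le e^{-t/20}\qquad\text{for }|P|\le N\text{ and complex }|\alpha|\le\tfrac1{200}.
\end{equation}
Then $G_t(z)\ge\theta$.
\end{lemma}

\begin{proof}
Write $G=G_t(z)$, and let $z_P(c)$ be the component of $z$ along the normalized $h_P$. The energy bound gives $\sum_{|P|\le N}\|z_P\|^2\ge\eta/(N+1)$. So $\|z_P\|^2\ge\eta'$ for some $|P|\le N$, where $\eta'>0$ depends only on $N$ and $\eta$.

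Let $0\le\chi\le1$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $y=\chi(a)z_P$. Since $a^2\sigma''(a)$ is bounded below for $|a|\ge\frac12$,
\[
\|y\|^2\ge\eta'-CG,\qquad\|ay\|^2+\|\partial_cy\|^2\le C(G+\tau^{-2}).
\]
Consider the Gabor transform
\[
\mathcal G(q,p)=(2\pi\tau)^{-1/4}\int e^{-(c-q)^2/4\tau-ipc}y(c)\,dc,
\]
and put $\alpha=q/2\tau-ip$. The measure $|\mathcal G|^2dq\,dp/2\pi$ has mass $\|y\|^2$. Its marginals are $|y|^2$ and $|\hat y|^2$, convolved with centred Gaussians of variances $\tau$ and $1/4\tau$. Therefore
\[
\int|\alpha|^2|\mathcal G|^2dq\,dp\le C(G+\tau^{-1}).
\]
On the support of $y$ we have $S=c^2/4\tau$, so $|\mathcal G|\le|\int e^{\alpha c-S}\chi(a)z_P\,dc|$. Suppose $|\alpha|\le\frac1{200}$. Removing $\chi$ changes the integral by at most $Ce^{-t/20}$, because $S\ge|c|/8$ where $\chi\ne1$. By \eqref{eq:small}, $|\mathcal G|\le Ce^{-t/20}$ on this set of $(q,p)$, whose area is $O(\tau)$. On its complement we use Chebyshev's inequality. Altogether,
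\[
\eta'-CG\le\|y\|^2\le C\tau e^{-t/10}+C(G+\tau^{-1}).
\]
For large $t$ this bounds $G$ from below.
\end{proof}

\subsection{The decay estimate}

\begin{proposition}\label{pr:decay}
Given $N$ and $\eta\in(0,1)$, there is $K$ with the following property. Let $T\ge0$, and let $w\in\cH$ satisfy
\begin{equation}\label{eq:orth}
|(\Phi_{P,j}(T),w)|\le e^{-K(1+T)}\|w\|\qquad\text{for }|P|\le N,\ j\le K(1+T).
\end{equation}
Then $\|U(T,T+1)^*w\|\le e^{-(N+1-\eta)}\|w\|$.
\end{proposition}

\begin{proof}
Let $E=N+1-\eta$ and $\|w\|=1$. Put $w(t)=U(T,t)^*w$ and $z(t)=e^{S(t)}w(t)$. Suppose, for a contradiction, that $\|w(T+1)\|>e^{-E}$. By \eqref{eq:convex} and Lemma \ref{le:basic}(2),
\begin{equation}\label{eq:twosided}
\|z(t)\|\ge\|w(t)\|\ge e^{-E(t-T)}\quad(t\ge T+1),\qquad\|z(T+1)\|\le Ce^{2QT}.
\end{equation}
Let $t_i=K_i(1+T)$ for $i=1,2$. We choose $K_1$, then $K_2$, then $K$, all independently of $T$ and $w$. Let $\theta$ and $t_*$ be given by Lemma \ref{le:gabor} for $N$ and $\eta/2$.

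\underline{Step 1: The frequency at time $t_1$.}
Put
\[
z_k(t)=e^{S(t)}U_k(T+1,t)^*e^{-H_0/k}w(T+1).
\]
By Lemma \ref{le:basic}(2), all the norms $\|e^{b|c|}w(T+1)\|$ are finite. So $z_k$ is regular, and $z_k(t)\to z(t)$ for each $t\ge T+1$. Let $\Lambda_k$ be its frequency and $\tilde\Lambda_k=\Lambda_k+C_0/(2\tau^2)$. By \eqref{eq:freq}, $\tilde\Lambda_k$ is nonincreasing, so
\[
(t_1-T-1)\tilde\Lambda_k(t_1)\le\log\|z_k(T+1)\|-\log\|z_k(t_1)\|+C_0/2.
\]
By \eqref{eq:twosided}, the limit of the right side is at most $C(1+T)+E(t_1-T)$. If $K_1$ is large, then for all large $k$,
\begin{equation}\label{eq:lowfreq}
\frac{(z_k,\bN z_k)}{\|z_k\|^2}\le\tilde\Lambda_k(t)\le N+1-\frac\eta2\qquad\text{for all }t\ge t_1.
\end{equation}

\underline{Step 2: The pairings are small on $[t_1,t_2]$.}
For $|P|\le N$ and $|\alpha|\le\frac1{200}$, let $\Phi_P^\alpha=\sum_j\alpha^j\Phi_{P,j}$. We have $(\Phi_P^\alpha(t),w(t))=(\Phi_P^\alpha(T),w)$. Hence \eqref{eq:asym} gives
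\begin{equation}\label{eq:pair}
|(e^{\alpha c-S}h_P,z(t))|\le e^{t/1000}\big(|(\Phi_P^\alpha(T),w)|+C_Ne^{-t/10}\|z(t)\|\big).
\end{equation}
Increase $K_1$ so that $K_1\ge t_*$ and $e^{t/1000}(e^{-t}+C_Ne^{-t/10})\le\frac12e^{-t/20}$ for $t\ge K_1$. Choose $K_2$ with $\theta\log(K_2/(K_1+1))>N+1$. Using \eqref{eq:orth} for $j\le K(1+T)$ and \eqref{eq:order} for larger $j$, we get
\[
|(\Phi_P^\alpha(T),w)|\le2e^{-K(1+T)}+C_N'2^{-K(1+T)}e^{(N+1+2Q)T}.
\]
Choose $K$ so that this is at most $e^{-(E+1)t_2}$. By \eqref{eq:twosided}, it is then at most $e^{-t}\|z(t)\|$ for $t\in[t_1,t_2]$. For such $t$, the left side of \eqref{eq:pair} is at most $\frac12e^{-t/20}\|z(t)\|$.

\underline{Step 3: The contradiction.}
Fix $t\in[t_1,t_2]$. For large $k$, the vector $\hat z_k=z_k(t)/\|z_k(t)\|$ satisfies \eqref{eq:small}. By \eqref{eq:lowfreq} and Lemma \ref{le:gabor}, $G_t(\hat z_k)\ge\theta$. Now \eqref{eq:freq}, the bound $\tilde\Lambda_k\ge0$ and Fatou's lemma give
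\[
N+1\ge\liminf_{k\to\infty}\int_{t_1}^{t_2}G_t(\hat z_k)\frac{dt}\tau\ge\theta\log\frac{1+t_2}{1+t_1}>N+1.\qedhere
\]
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{th:ope}(2)]
Let $r=e^{-T}$, and take $K$ from Proposition \ref{pr:decay} for $N$ and $\eta/2$. Let $\mathcal J$ be the set of indices in \eqref{eq:orth}. For $g\in L^2((0,T);\cH)$, put $w=\int_0^TU(t,T)^*g(t)\,dt$. We claim that
\begin{equation}\label{eq:obs}
\|w\|^2\le\frac1\eta\int_0^Te^{-2E(T-t)}\|g(t)\|^2dt+e^{2K(1+T)}\sum_{\mathcal J}|(\Phi_{P,j}(T),w)|^2.
\end{equation}
By continuity we may take $g\in C_c^\infty(0,T)\otimes\cD$. The claim is immediate if $w=0$ or if \eqref{eq:orth} fails, so assume otherwise.

The path $w_k(t)=\int_0^tU_k(s,t)^*g(s)\,ds$ is regular, and $w_k(T)\to w$. Integrating \eqref{eq:energy} with $\cS=E(t-T)$ gives
\[
\big(w_k(T),(H_k(T)-E)w_k(T)\big)\le\frac12\int_0^Te^{-2E(T-t)}\|g(t)\|^2dt.
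\]
After time $T$ the unweighted frequency is nonincreasing, so
\[
\frac{(w_k(T),H_k(T)w_k(T))}{\|w_k(T)\|^2}\ge\log\frac{\|w_k(T)\|}{\|U_k(T,T+1)^*w_k(T)\|}.
\]
By Proposition \ref{pr:decay}, the lower limit of the right side is at least $E+\eta/2$. This proves \eqref{eq:obs}.

By \eqref{eq:obs}, the map
\[
\Big(\eta^{-1/2}e^{-E(T-\cdot)}g,\ \big(e^{K(1+T)}(\Phi_{P,j}(T),w)\big)_{\mathcal J}\Big)\longmapsto w
\]
is a well defined contraction from a subspace of $L^2((0,T);\cH)\oplus\C^{\mathcal J}$ to $\cH$. Extend it by continuity, and by zero on the orthogonal complement. Applying its adjoint to $A$ produces a function $v$ and numbers $C_{P,j}$, linear in $A$, such that
\begin{gather*}
(A,w)=\int_0^T(v(t),g(t))\,dt+\Big(\sum_{\mathcal J}C_{P,j}\Phi_{P,j}(T),w\Big)\qquad\text{for all }g,\\
\eta\int_0^Te^{2E(T-t)}\|v(t)\|^2dt+e^{-2K(1+T)}\sum_{\mathcal J}|C_{P,j}|^2\le\|A\|^2.
\end{gather*}
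The first line says that $v(t)=U(t,T)\big(A-\sum C_{P,j}\Phi_{P,j}(T)\big)$. In particular $\|v(t)\|$ is nondecreasing. The second line then gives
\[
\eta\,\|v(t)\|^2\,\frac{e^{2E(T-t)}-1}{2E}\le\|A\|^2,\qquad|C_{P,j}|\le(e/r)^K\|A\|.
\]
The left side of \eqref{eq:ope} is $|\cO(v(t))|$ with $R=e^{-t}$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ope}(3)]
Let $w$ be orthogonal to all $\Phi_{P,j}(t)$. Taking $\cO=(w,\cdot)$ and $N\to\infty$ in \eqref{eq:ope} gives $(w,U(t,T)w)=0$ for $T>t$. As $T\downarrow t$, we have $I(t,T)\to0$ and hence $U(t,T)w\to w$. So $w=0$, and the $\Theta_m(t)$ form an orthonormal basis. The series is Parseval's identity, and it converges absolutely by Cauchy--Schwarz. Its partial sums come from orthogonal projections, which approximate $U(t,T)A$ at least as well as the combination found in (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ope}(4)]
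For $n\ge1$, let $\phi(t)=n(t-T)+(t-T)_+$. Let $w$ be a regular path with compact support in $(0,\infty)$. Integrate \eqref{eq:energy} with $\cS=\phi$ over $(0,T)$ and over $(T,\infty)$, and add the results. The terms with $H_k(T)$ cancel, leaving
\[
\|w(T)\|^2\le\frac12\int\|e^\phi(\partial_t+H_k)w\|^2dt.
\]
So there is $v_k$ with $\int\|e^{-\phi}v_k\|^2dt\le\|A\|^2$ and $\int(v_k,(\partial_t+H_k)w)\,dt=(A,w(T))$ for all such $w$. Then $\mathbf 1_{t<T}U_k(t,T)A-v_k$ is a $k$-solution. Take a weak limit, apply Lemma \ref{le:weak}, and average over unit time intervals. This gives a local field $F^{(n)}$ with
\[
\|U(t,T)A-F^{(n)}(t)\|\le C_ne^{-n(T-t)}\|A\|\ \ (t\le T),\qquad\|F^{(n)}(t)\|\le C_ne^{(n+1)(t-T)}\|A\|\ \ (t\ge T).
\]
The fields $F_0=F^{(1)}$ and $F_n=r^{-n}(F^{(n+1)}-F^{(n)})$ have the required properties.
\end{proof}

\section{Reflection and fusion -- Proofs of Theorems \ref{th:refl} and \ref{th:fusion}}\label{sec:refl}

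Near a vertex field with $\alpha$ close to $Q$, the mean $B_t$ follows the line $Qt$, where the interaction $I^-$ is very weak. We use this to transfer results from Liouville theory.

\subsection{Input from Liouville theory}
Define $U^+(s,t)$ like $U(s,t)$, with $I^+$ in place of $I$. Let $H_L\ge0$ be the Liouville Hamiltonian of \cite{GKRV} minus $Q^2/2$. Its semigroup is the Feynman--Kac semigroup of $X$ with weight $\exp(-\mu\int e^{\gamma B_u}\mathsf M_+(du\,d\theta))$. By Girsanov's theorem,
\begin{equation}\label{eq:J}
U^+(s,t)J_t=J_se^{-(t-s)H_L},\qquad J_tg(c,Y):=e^{Qc-Q^2t/2}g(c-Qt,Y).
\end{equation}
We use three known results.

\begin{enumerate}
\item[(L1)] \cite[Theorem 1.2]{BGKRV}. For $\alpha<Q$ let $\Psi_\alpha=e^{(\alpha-Q)c}\E^\alpha[e^{-I^+(0,\infty)}|X_0=(c,Y)]$. This family extends to all $\alpha\in\C$, and $e^{\beta\min(c,0)}\Psi_\alpha$ is a holomorphic $\cH$-valued function on $\{|\Re\alpha-Q|<\beta\}$ for each $\beta>0$. Moreover $\Psi_\alpha=\cR(\alpha)\Psi_{2Q-\alpha}$.
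\item[(L2)] (Plancherel formula \cite{GKRV}.) The spectral projection of $H_L$ onto $[0,1)$ is
\[
g\mapsto\frac1{2\pi}\int_0^{\sqrt2}(\Psi_{Q+ip},g)\Psi_{Q+ip}\,dp.
\]
\item[(L3)] (DOZZ formula for the disc amplitude \cite{GKRV,KRV}.) Let $\alpha_1,\alpha_2$ be as in Theorem \ref{th:fusion} and $0<|z|<1$. The function
$\cU_z=e^{-Qc}\E[V_{\alpha_1}(z)V_{\alpha_2}(0)e^{-\mu M_+(\D)}|X_0=(c,Y)]$
belongs to $\cH$, and
\[
(\Psi_{Q+ip},\cU_z)=\tfrac12C^{\rm DOZZ}(\alpha_1,\alpha_2,Q-ip)|z|^{D+p^2/2}.
\]
\end{enumerate}

We have $e^{-sH_L}\Psi_\alpha=e^{s(\alpha-Q)^2/2}\Psi_\alpha$, by the Markov property for $\alpha<Q$ and by continuation in general. The proof of Lemma \ref{le:basic}(2) shows that $e^{\beta c_+}e^{-sH_L}$ is bounded. Apply this to $\Psi_\alpha\mathbf 1_{c>0}$, and use domination by $e^{-sH_0}$ for $\Psi_\alpha\mathbf 1_{c\le0}$. We find that $e^{\beta c}\Psi_\alpha$ is holomorphic with values in $\cH$ for $|\Re\alpha-Q|<\beta$. By Lemma \ref{le:basic}(1), for any $s>0$ and locally uniformly in this strip,
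\begin{equation}\label{eq:psi}
|\Psi_\alpha|\le Ce^{-\beta c}m_s(Y).
\end{equation}

\begin{lemma}\label{le:compare}
Let $b\in\R$ and $\lambda\in(0,1)$, and let $s$ be large enough. If $t+s\le n\le n'\le n+1$ and $|g|\le e^{bc}m_s(Y)$, then
\[
\big\|U(t,n')g-U(t,n)U^+(n,n')g\big\|\le Ce^{Ct}\exp\Big(\Big(\frac{b^2}2-\lambda(2+\gamma b)\Big)n\Big).
\]
\end{lemma}

\begin{proof}
Choose $q<\infty$ with $1/p:=\lambda+1/q<1$. Take $s$ so large that $m_s\in L^q(\nu)$ and Lemma \ref{le:basic}(3) applies with this $p$. Let $t'=t+s$. With $t'$ in place of $t$, the difference in the claim is bounded pointwise by
\[
e^{bc+b^2(n'-t')/2}\,\E^b\big[(1-e^{-I^-(n,n')})\,m_s(Y_{n'})\,\big|\,X_{t'}=(c,Y)\big].
\]
By H\"older's inequality and \eqref{eq:mean}, the expectation has $L^p(\nu)$-norm at most $Ce^{-\lambda\gamma c}e^{-\lambda(2+\gamma b)(n-t')}$. Now apply Lemma \ref{le:basic}(3) to $U(t,t')$.
\end{proof}

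\subsection{The reflection relations}

\begin{proof}[Proof of Theorem \ref{th:refl}]
\underline{Step 1: Continuation across $Q$.}
Put $g_\alpha(t)=e^{-(\alpha-Q)^2t/2}J_t\Psi_\alpha$. By \eqref{eq:J} and (L1),
\[
U^+(s,t)g_\alpha(t)=g_\alpha(s),\qquad g_\alpha=\cR(\alpha)g_{2Q-\alpha}.
\]
Let $\beta>|\Re\alpha-Q|$ and $b=Q-\beta$. By \eqref{eq:psi},
\[
|g_\alpha(n)|\le Ce^{bc}m_s(Y)\exp\Big(\frac n2\big(\beta^2-b^2-\Re[(\alpha-Q)^2]\big)\Big).
\]
Define
\[
\kappa(\alpha)=2+\gamma\big(Q-|\Re\alpha-Q|\big)-\tfrac12(\Im\alpha)^2,\qquad\mathcal W=\{\alpha:\kappa(\alpha)>0\}.
\]
The set $\mathcal W$ is open, convex and invariant under $\alpha\mapsto2Q-\alpha$. It contains $\{0\le\Re\alpha\le2Q,\ |\Im\alpha|<2\}$.

Apply Lemma \ref{le:compare} with $\beta$ close to $|\Re\alpha-Q|$ and $\lambda$ close to $1$, and sum over unit steps. It follows that $V_\alpha^+(t)=\lim_{n\to\infty}U(t,n)g_\alpha(n)$ exists in $\cH$, locally uniformly in $\mathcal W$. More precisely, for $0<\kappa<\kappa(\alpha)$ and $n\ge t+s$,
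\begin{equation}\label{eq:rate}
\|V_\alpha^+(t)-U(t,n)g_\alpha(n)\|\le Ce^{Ct}e^{-\kappa n}.
\end{equation}
So $V^+_\alpha(t)$ is holomorphic in $\mathcal W$, and $V_\alpha^+=\cR(\alpha)V^+_{2Q-\alpha}$. Taking $n=t+s$ and using Lemma \ref{le:basic}(3) shows that $V_\alpha^+$ is a local field.

For real $\alpha\in(-2/\gamma,Q)$, Girsanov's theorem gives
\[
U(t,n)g_\alpha(n)=e^{\alpha c-\alpha^2t/2}\,\E^\alpha\big[e^{-I^+(t,\infty)-I^-(t,n)}\,\big|\,X_t=(c,Y)\big].
\]
This decreases to \eqref{eq:vertex}, so $V_\alpha^+=V_\alpha$ for these $\alpha$.

\underline{Step 2: The whole strip.}
The symmetry $\varphi\mapsto-\varphi$ gives a holomorphic family $V_\alpha^-$ on $-\mathcal W$. It equals $V_\alpha$ on $(-Q,2/\gamma)$ and satisfies $V^-_{-\alpha}=\cR(\alpha)V^-_{\alpha-2Q}$. The two families agree on a real interval, and hence on the convex set $\mathcal W\cap(-\mathcal W)$. This continues $V_\alpha$ holomorphically to $\mathcal W\cup(-\mathcal W)$.

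Near the segment $\{\Re\alpha=-2Q,\ |\Im\alpha|<2\}$, the two relations combine to
\[
V_{\alpha+4Q}=\cR(\alpha+4Q)\,\cR(\alpha+2Q)\,V_\alpha.
\]
This recursion continues $V_\alpha$ meromorphically to the whole strip. Both relations persist by the identity theorem.
\end{proof}

\subsection{Fusion of vertex fields}

\begin{proof}[Proof of Theorem \ref{th:fusion}]
Let the spectator be at distance $e^{-t}$. Constants may depend on $t$. Fix a large $s$, and put $T=\log|x|^{-1}-1-s$. Let $A$ be the insertion of radius $e^{-T}$ defined by $V_{\alpha_1}(x)V_{\alpha_2}(0)$. For $n\le T$, let $u(n)$ be the same product conditioned on $X_n$, with only the interaction $I^+$ present. Passing to the rescaled field $\varphi(e^{-n}\cdot)-Qn$ gives
\[
u(n)=e^{-Dn}J_n\,\cU_{e^nx}.
\]
Likewise, \eqref{eq:J} and the Markov property give $\cU_{e^{-s'}z}=e^{-Ds'}e^{-s'H_L}\cU_z$ for $s'\ge0$.

\underline{Step 1: Removing $I^-$ from the small disc.}
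Write $u(T)-A=e^{-DT}J_Td$, and let $z=e^Tx$. Our assumptions force $\alpha_1,\alpha_2>0$. So the Girsanov shift produced by the two vertex fields is nonnegative. It increases $M_+$ and decreases $M_-$. With $\mathsf PY$ the harmonic extension of $Y$, we get
\[
0\le d\le Ce^{(\alpha_1+\alpha_2-Q)c+\alpha_1\mathsf PY(z)}\,\E\Big[e^{-\mu e^{\gamma c}M_+(\D)}\Big(1-e^{-\mu e^{-\gamma c-2\gamma QT}M_-(\D)}\Big)\Big|X_0=(0,Y)\Big].
\]
Now $e^{(\alpha_1+\alpha_2-Q)c}e^{-\mu e^{\gamma c}M_+(\D)}\le CM_+(\D)^{-(\alpha_1+\alpha_2-Q)/\gamma}$, which has all moments when $Y$ has law $\nu$. By H\"older's inequality,
\[
\|d(c,\cdot)\|_{L^{3/2}(\nu)}\le Ce^{-\gamma c/2-\gamma QT}.
\]
For $t'=t+s$, we have $U(t',T)J_Td\le J_{t'}e^{-(T-t')H_0}d$. Since $\gamma Q-\gamma^2/8>2$, Lemma \ref{le:basic}(3) gives
\[
\|U(t,T)(u(T)-A)\|\le C|x|^{D+2}.
\]

\underline{Step 2: High energies.}
Split $\cU_z=\cU_z^{\rm lo}+\cU_z^{\rm hi}$ according to $H_L<1$ and $H_L\ge1$, and split $u$ accordingly. By rotation invariance, $\|\cU_z\|$ is constant on $|z|=1/e$. The spectral theorem and Lemma \ref{le:basic}(1) give $|\cU_z^{\rm hi}|\le C|z|^{D+1}m_s$ for $|z|\le e^{-1-s}$. Hence
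\[
|u^{\rm hi}(n)|\le C|x|^{D+1}e^{n-Q^2n/2}e^{Qc}m_s(Y),\qquad n\le T.
\]
Also $U^+(n,n')u^{\rm hi}(n')=u^{\rm hi}(n)$. By Lemma \ref{le:compare} with $b=Q$ and $\lambda=\frac12$, the increments of $U(t,n)u^{\rm hi}(n)$ over unit steps are at most $C|x|^{D+1}e^{-n}$. Its value at $n=t+s$ is $O(|x|^{D+1})$ by Lemma \ref{le:basic}(3). Therefore $\|U(t,T)u^{\rm hi}(T)\|\le C|x|^{D+1}$.

\underline{Step 3: Low energies.}
By (L2) and (L3),
\[
u^{\rm lo}(T)=\frac1{4\pi}\int_0^{\sqrt2}C^{\rm DOZZ}(\alpha_1,\alpha_2,Q-ip)\,|x|^{D+p^2/2}g_{Q+ip}(T)\,dp.
\]
For our $\alpha_1,\alpha_2$, the explicit DOZZ formula is analytic in real $p$ and has a simple zero at $p=0$. By \eqref{eq:rate} with $\kappa=2$, replacing $U(t,T)g_{Q+ip}(T)$ by $V_{Q+ip}(t)$ costs $O(|x|^{D+2})$. This proves the first formula in (1).

Since $\cR(Q)=-1$, we have $V_Q=0$. So the integrand vanishes to second order at $p=0$. The second formula follows from $\int_0^\infty p^2e^{-Lp^2/2}dp=\sqrt{\pi/2}\,L^{-3/2}$.

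\underline{Step 4: No finite expansion exists.}
Suppose there is an expansion as in (2). Let $\cO$ be a bounded observable supported away from the origin, with $\cf{F_i\,\cO}=0$ for all $i$. By (1),
\[
\int_0^{\sqrt2}e^{-Lp^2/2}\,C^{\rm DOZZ}(\alpha_1,\alpha_2,Q-ip)\cf{V_{Q+ip}\,\cO}\,dp
\]
decays exponentially as $L\to\infty$. By Watson's lemma, all Taylor coefficients of $\cf{V_\alpha\,\cO}$ at $\alpha=Q$ vanish. Theorem \ref{th:refl} then gives $\cf{V_\alpha\,\cO}=0$ for all $\alpha$. Bounded observables supported away from the origin separate local fields, because the law of $X_t$ is equivalent to $dc\otimes\nu$. Hence every $V_\alpha$ lies in the span of the $F_i$.

On the other hand, summing \eqref{eq:approx} over unit steps and using \eqref{eq:convex} gives
\[
\|e^{-S(t)}(V_\alpha(t)-f_1^\alpha(t))\|\le Ce^{-t/5}\qquad\text{for real }|\alpha|\le\tfrac1{100}.
\]
A nontrivial finite combination of these $f_1^\alpha(t)$ has $L^2[-1,1]$-norm at least a positive constant times $e^{-t/20000}$. So these $V_\alpha$ are linearly independent, which is a contradiction.
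\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBD} O. Abdelghani, R. Bauerschmidt, T. Bodineau and B. Dagallier, \emph{Log-Sobolev inequality for the sinh-Gordon model}, arXiv:2609.28091.

\bibitem{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967).

\bibitem{BOW} N. Barashkov, J. Oikarinen and M. D. Wong, \emph{Small deviations of Gaussian multiplicative chaos and the free energy of the two-dimensional massless Sinh-Gordon model}, preprint (2024).

\bibitem{BGKRV} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes and V. Vargas, \emph{The Virasoro structure and the scattering matrix for Liouville conformal field theory}, Probab. Math. Phys. 5 (2024); arXiv:2204.02745.

\bibitem{BW} G. Baverez and M. D. Wong, \emph{Fusion asymptotics for Liouville correlation functions}, arXiv:1807.10207.

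\bibitem{Bos} H. Bostelmann, \emph{Operator product expansions as a consequence of phase space properties}, J. Math. Phys. 46 (2005).

\bibitem{EKPV} L. Escauriaza, C. Kenig, G. Ponce and L. Vega, \emph{Hardy's uncertainty principle, convexity and Schr\"odinger evolutions}, J. Eur. Math. Soc. 10 (2008).

\bibitem{FLZZ} V. Fateev, S. Lukyanov, A. Zamolodchikov and Al. Zamolodchikov, \emph{Expectation values of local fields in Bullough-Dodd model and integrable perturbed conformal field theories}, Nucl. Phys. B 516 (1998); hep-th/9709034.

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).

\bibitem{GP} M. Gubinelli and P. Paulovics, \emph{Composite local observables of sine-Gordon via stochastic analysis}, arXiv:2611.14296.

\bibitem{GGV} C. Guillarmou, T. Gunaratnam and V. Vargas, \emph{2d Sinh-Gordon model on the infinite cylinder}, preprint (2024).

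\bibitem{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes and V. Vargas, \emph{Conformal bootstrap in Liouville theory}, Acta Math. 233 (2024); arXiv:2005.11530.

\bibitem{HK} S. Hollands and C. Kopper, \emph{The operator product expansion converges in perturbative field theory}, Comm. Math. Phys. 313 (2012).

\bibitem{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).

\bibitem{KVW} A. Karrila, T. Virtanen and C. Webb, \emph{Operator product expansions of derivative fields in the sine-Gordon model}, arXiv:2503.21326.

\bibitem{KLM} R. Konik, M. L\'ajer and G. Mussardo, \emph{Approaching the self-dual point of the sinh-Gordon model}, arXiv:2007.00154.

\bibitem{KRV} A. Kupiainen, R. Rhodes and V. Vargas, \emph{Integrability of Liouville theory: proof of the DOZZ formula}, Ann. of Math. 191 (2020).

\bibitem{Nelson} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973).

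\bibitem{PRER} D. Pappadopulo, S. Rychkov, J. Espin and R. Rattazzi, \emph{OPE convergence in conformal field theory}, Phys. Rev. D 86 (2012).

\bibitem{Phillips} R. S. Phillips, \emph{Perturbation theory for semi-groups of linear operators}, Trans. Amer. Math. Soc. 74 (1953).

\bibitem{RV} R. Rhodes and V. Vargas, \emph{Gaussian multiplicative chaos and applications: a review}, Probab. Surv. 11 (2014).

\bibitem{Wilson} K. G. Wilson, \emph{Non-Lagrangian models of current algebra}, Phys. Rev. 179 (1969).

\end{thebibliography}

\end{document}
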